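\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{tm}{Theorem}[section]
\newtheorem{prop}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\un}{\mathbf 1}
\newcommand{\K}{\mathrm K}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bQ}{\mathbf Q}

\begin{document}
\title[Morava motives and Galois cohomology]{Morava motives, Galois cohomology and the guiding principle for projective homogeneous varieties}
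\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Morava E-theory motives that split over the function field of a $\K(n)$-isotropic variety. They are direct sums of invertible motives, and the invertible ones form a group isomorphic to $H^{n+1}(k,\QQ_p/\ZZ_p(n))$. As an application we prove, for all direct summands of the motives of projective homogeneous varieties of inner type, a conjecture of Lavrenov and Sechin and the guiding principle that relates Morava motives to cohomological invariants. The results hold at all primes and heights.
\end{abstract}
\maketitle

\section{Introduction}

A twisted flag variety can be measured in two ways. One can attach to it classes in Galois cohomology, such as Tits algebras, the Rost invariant or the invariants $e_n$ of quadratic forms. One can also decompose its motive with respect to an oriented cohomology theory. By a theorem of Panin \cite{Pa}, the $\K^0$-motive is described by classes of degree two. The Morava K-theory $\K(n)$ is expected to play the same role in degree $n+1$.

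In this article we confirm this expectation. We identify $H^{n+1}(k,\QQ_p/\ZZ_p(n))$ with a group of invertible Morava motives (Theorem~\ref{A}). We then show that the first non-split Morava motive of a projective homogeneous variety, or of any of its summands, is a sum of these (Theorem~\ref{B}).

Throughout, $p$ is a prime, $n\ge1$, and $k$ is a field of characteristic $0$ containing the $p$-th roots of unity. We put
$$\Br_n(k)=H^{n+1}(k,\QQ_p/\ZZ_p(n)),\qquad b=(p^n-1)/(p-1).$$

\subsection{Overview of the guiding principle}

Following Voevodsky's program \cite{Vo1}, Sechin and Semenov \cite{SS} proposed a \emph{guiding principle}: the $\K(n)$-motive of a projective homogeneous variety should split exactly when its $p$-primary cohomological invariants of degree at most $n+1$ vanish. Evidence comes from quadrics and from the Rost invariant \cite{SS,LP}. The principle also motivates the computations for orthogonal groups and generic quadrics by Geldhauser, Lavrenov, Petrov and Sechin \cite{GLPS}.

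The closest earlier work is due to Lavrenov and Sechin \cite{LS}. For $p=2$ they attach an invertible $\K(n)$-motive $L_\alpha$ to each $\alpha\in H^{n+1}(k,\ZZ/2)$. They announce a construction by Sechin for $\ZZ/p^r$-coefficients over fields with enough roots of unity, and they prove one direction of the guiding principle: splitting excludes invariants. In the other direction they make the following conjecture.
\begin{quote}
If a geometrically split Chow motive $M$ has split $\K(m)$-motives for all $m<n$, then its $\K(n)$-motive is a sum of Tate twists of the $L_\alpha$.
\end{quote}
The cases recorded in \cite{LS} are homogeneous varieties for $n=1$, whole quadrics, summands of quadrics for $n\le3$, and some motives of exceptional groups. The general problem is to produce a Galois cohomology class from a motive alone.

\subsection{Overview of results}

\subsubsection{Classification of Morava motives}

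We work with the algebraic Morava E-theory $E$ of height $n$. Its reduction modulo the maximal ideal is $\K(n)$, with the grading forgotten and the coefficients extended to an algebraically closed field. Decompositions of $\K(n)$-motives are understood after this extension, which does not affect whether a summand of a homogeneous variety is split. A smooth projective geometrically connected variety is \emph{$n$-isotropic} if its $\K(n)$-theory contains a class of non-zero degree.

\begin{tm}\label{A}
There is an injective homomorphism $\alpha\mapsto L_\alpha$, natural in $k$, from $\Br_n(k)$ to the Picard group of $E$-motives over $k$, with the following property. An $E$-motive splits over the function field of an $n$-isotropic variety if and only if it is isomorphic to $L_{\alpha_1}\oplus\dots\oplus L_{\alpha_r}$ for some $\alpha_i\in\Br_n(k)$.
\end{tm}

The proof has three ingredients.
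\begin{enumerate}[(i)]
\item \emph{A normal form.} If the splitting field kills no class of $\Br_n(k)$, then the descent cocycle of the motive can be written with cobordism classes of codimension greater than $b$. Here we use the slice filtration and the norm residue theorem.
\item \emph{Vanishing.} Such a cocycle is trivial in an analogue of the $J$-invariant of \cite{PS}. Here we use Vishik's symmetric operations, in an argument modelled on Browder's infinite implications for H-spaces \cite{Bw}.
\item \emph{An exponential.} An operation derived from \cite{RWY} turns Galois cohomology classes into multiplicative cocycles.
\end{enumerate}

\subsubsection{Applications to homogeneous varieties}

In the next two theorems $M$ is a direct summand of the Chow motive, with $\ZZ_p$-coefficients, of a projective homogeneous variety under a semisimple group of inner type. Summands with $\ZZ$- or $\mathbb F_p$-coefficients give rise to such $M$. By \cite{VY}, $M$ determines motives $M_{\K(m)}$ and $M_E$.

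\begin{tm}\label{B}
If $M_{\K(m)}$ is split for $1\le m<n$, then $M_E\cong\bigoplus_iL_{\alpha_i}$ for a unique multiset of classes $\alpha_i\in\Br_n(k)$. Without this assumption, every invertible summand of $M_E$ is of the form $L_\alpha$.
\end{tm}

Taking the least $n$ for which $M_{\K(n)}$ is not split, we attach canonical non-zero Galois cohomology classes to every non-split $M$. They vanish over every splitting field of $M$.

\begin{tm}[The guiding principle]\label{C}
The following are equivalent.
\begin{enumerate}[{\rm(i)}]
\item The motives $M_{\K(m)}$ are split for $1\le m\le n$.
\item There is a field extension $K/k$ such that $M_K$ is split and $\Br_m(k)\to\Br_m(K)$ is injective for $1\le m\le n$.
\end{enumerate}
\end{tm}

For whole varieties, (i)$\Rightarrow$(ii) is essentially \cite[Theorem~8.3]{LS}. Our proofs do not use the classification of simple groups. The conjecture of \cite{LS} is stated for all geometrically split Chow motives, and we make no claim about those not covered by Theorems~\ref{A} and~\ref{B}.

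\section{Background on Morava motives}

All varieties are smooth and quasi-projective. Those denoted by $X$ or $Y$ are projective and geometrically connected. On a power of $Y$ the factors are numbered from $0$, and subscripts indicate pullbacks along projections.

\subsection{Morava E-theory}

Let $\Omega^*$ be algebraic cobordism \cite{LM} and $\LL$ the Lazard ring. Write $\BP_*=\ZZ_{(p)}[v_1,v_2,\dots]$ with Araki's generators, and $v_0=p$. Let $\kappa$ be any algebraically closed field of characteristic $p$, let $W$ be its ring of Witt vectors, and let $O=W[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\m$. Send $v_i$ to $u_i$ for $0<i<n$, to $1$ for $i=n$, and to $0$ for $i>n$. Put
$$E(Z)=\Omega^*(Z)\otimes_\LL O,\qquad h(Z)=E(Z)/\m .$$
The topological filtration $\tau^j$ is spanned by the classes of codimension at least $j$, and it vanishes for $j>\dim Z$. For connected $Z$ the ideal $\tau^1$ is the kernel of the \emph{rank} $\varepsilon$, the restriction to the generic point. We write $\deg$ for the pushforward to the point.

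Motives are defined with the correspondences $E(Z\times Z')$, so Tate twists are trivial. A motive is \emph{split} if it is isomorphic to $\un^r$. It is \emph{split at} a prime $\p\subset O$ if it is split for the theory $E\otimes_OO_\p$. By \emph{morphisms over $Y$} we mean those given by $E(Y\times Z\times Z')$. The next lemma is well known, cf.\ \cite{VZ} and \cite[Appendix~A]{LS}.

\begin{lm}\label{nil}
For any free theory, morphisms over $k(Y)$ lift to $Y$, and an endomorphism over $Y$ that vanishes over $k(Y)$ is nilpotent. Hence decompositions and isomorphisms lift from $k(Y)$ to $Y$.
\end{lm}
\begin{proof}
The first claim is the localization property. If $f$ vanishes over the generic point of $Y$, then by specialization it vanishes over every point. By resolution of singularities and the projection formula, composition with $f$ then lowers the dimension of the support in $Y$ of any correspondence.
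\end{proof}

\subsection{Isotropic varieties}

Following Vishik \cite{V4}, we call $Y$ \emph{$n$-isotropic} if there is $z\in E(Y)$ with $\deg z=1$. The ideal $\deg\Omega^*(Y)\subset\LL$ is finitely generated and invariant. By Landweber's classification of invariant primes, an $n$-isotropic variety is therefore $m$-isotropic for all $m\le n$.

Suppose that $f\colon Y\to Y_0$ has an $n$-isotropic generic fiber. Some $f_*z$ then has rank $1$ and is invertible, so we can arrange that $f_*z=1$. Thus $\M(Y_0)$ is a summand of $\M(Y)$, and $Y$ is $n$-isotropic if $Y_0$ is.

A \emph{tower} over $k$ is a well-ordered chain of fields, continuous at limit stages, in which each field is followed by the function field of an $n$-isotropic variety over it. The previous paragraph and transfinite induction give two facts. A variety that becomes $n$-isotropic at the top of a tower is $n$-isotropic. A motive that splits at the top splits over $k(Y)$ for some $n$-isotropic $Y$.

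A field is \emph{$n$-closed} if all $n$-isotropic varieties over it have rational points. Every field has an \emph{$n$-closure}, that is, an $n$-closed top of a tower.

\subsection{Cocycles}

Let $N$ be a motive that splits over $K=k(Y)$. By Lemma~\ref{nil} there is an isomorphism $s\colon\un^r\to N$ over $Y$. The \emph{cocycle} of $N$ is
$$g=s_0^{-1}s_1\in\mathrm{GL}_r(E(Y\times Y)).$$
It satisfies $g_{02}=g_{01}g_{12}$ and restricts to $1$ on the diagonal, so $g\equiv1$ modulo $\tau^1$.

Suppose that $z\in E(Y)$ has degree $1$. Multiplying a morphism over $Y$ by $z$ and pushing forward gives its \emph{average}, a morphism over $k$. Averaging fixes the morphisms defined over $k$ and commutes with composition by them.

\begin{lm}\label{desc}
Let $Y$ be $n$-isotropic. A morphism over $k$ that is invertible over $K$ is invertible, and the same holds for $E\otimes_OO_\p$. Isomorphism classes of motives split by $K$ correspond bijectively to cocycles modulo coboundaries, compatibly with tensor products and field extensions.
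\end{lm}
\begin{proof}
For the first claim, invert over $Y$ by Lemma~\ref{nil} and average the inverse. A morphism over $Y$ whose two pullbacks to $Y\times Y$ agree is equal to its average, so the cocycle determines the motive. A cocycle $g$ is realized by the summand of $\M(Y)^r$ with projector $g_{01}z_1$.
\end{proof}

For arbitrary $Y$, let $T$ be the quotient of $h(Y_K)$ by the kernel of the pairing $\deg(xy)$. It is finite-dimensional, because the ranks of Gram matrices are bounded by complex realization. Since $Y(K)\ne\emptyset$, the rank is defined on $T$. Let $A\subset T$ be the image of $h(Y)$, let $A^+$ be its ideal of rank zero, and put
$$J(Y)=T/A^+T .$$
We map $E(Y\times Y)$ to $J(Y)$ by passing to the generic point of the factor number $0$. Whether $g$ maps to $1$ does not depend on $s$.

\begin{lm}\label{split}
If $Y$ is $n$-isotropic and the cocycle of $N$ is trivial in $J(Y)$, then $N$ is split.
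\end{lm}
\begin{proof}
A numerically trivial $x\in h(Y)$ stays so over $K$. Otherwise there is $w\in h(Y\times Y)$ such that $\mathrm{pr}_{0*}(x_1w)$ is invertible. After multiplying $w$ by a class from the factor $0$ we get $\deg(x_1w)=1$, a contradiction.

The numerical quotient of $h(Y)$ is non-zero and $\tau^1$ is nilpotent. So some numerically non-trivial $z$ has $z\tau^1$ numerically trivial. Then $\deg z\ne0$, and we may assume $\deg z=1$. The functional $\deg(z\,\cdot)$ factors through $J(Y)$, so it sends $g$ to $1$. The average of $s$ with respect to a lift of $z$ is therefore invertible over $K$, and Lemma~\ref{desc} applies.
\end{proof}

\section{Background on Galois cohomology}

\subsection{\v Cech simplicial schemes}

Let $\X$ be the \v Cech simplicial scheme of $Y$, and let $\widetilde\X$ be the cofiber of $\X_+\to S^0$. The Beilinson--Lichtenbaum form of the norm residue theorem \cite{Vo2} gives, for a $p$-primary torsion group $\Lambda$,
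\begin{equation}\label{BL1}
H^{a,w}(\widetilde\X;\Lambda)=0\quad\text{for }a\le w+1 .
\end{equation}
It also gives an exact sequence
\begin{equation}\label{BL2}
0\to H^{n+2,n}(\X;\ZZ_{(p)})\to\Br_n(k)\to H^0(\X,\mathcal Br_n)\to H^{n+3,n}(\X;\ZZ_{(p)}),
\end{equation}
where $\mathcal Br_n$ is the sheaf of unramified classes. The first term is the kernel of $\Br_n(k)\to\Br_n(k(Y))$, and it equals $H^{n+2,n}(\widetilde\X;\QQ_p/\ZZ_p)$. If it vanishes, then $H^{n+2,n}(\widetilde\X;\Lambda)=0$ for every divisible $p$-primary $\Lambda$.

\subsection{Norm varieties}

The $p$-torsion of $\Br_n(k)$ is $K^M_{n+1}(k)/p$. A non-zero symbol $\beta$ in this group has a \emph{norm variety} $X$ of dimension $p^n-1$ with the following properties.
\begin{enumerate}[(N1)]
\item The symbol vanishes over a field if and only if $X$ has a zero-cycle of degree prime to $p$ over that field. The class $[X]$ is a polynomial generator of $\LL_{(p)}$, so $X$ is $n$-isotropic \cite{SJ}.
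\item For $Y=X$, the first term of \eqref{BL2} is generated by the class $\delta$ corresponding to $\beta$, and the last term is zero \cite[Theorem~1.15]{MS}.
\item If a cocycle $\rho\in\mathrm{CH}^b(X\times X)/p$ represents $Q_{n-1}\cdots Q_1\delta\in H^{2b+1,b}(\X;\ZZ/p)$, then $\rho^{p-1}$ has non-zero degree on $X_{k(X)}$ (see \cite[Section~5]{Vo2} and \cite{Ro}).
\end{enumerate}
The image of $\LL$ in $\kappa$ vanishes in dimensions strictly between $0$ and $p^n-1$, and zero-cycles on $X$ have degree divisible by $p$. Hence
\begin{equation}\label{deg}
\deg\tau^1h(X)=0 .
\end{equation}
For the same reason $X$ is not $(n+1)$-isotropic.

There is a tower of norm varieties of non-zero symbols with $\Br_n=0$ at the top. We call it a \emph{norm tower}. In particular, each class in $\Br_n(k)$ is killed by an $n$-isotropic variety, and $\Br_n$ vanishes on $n$-closed fields. By (N2), a non-zero class is a non-zero symbol at the last stage of a norm tower at which it survives.

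\begin{lm}\label{inj}
If $Y$ is $(n+1)$-isotropic, then $\Br_n(k)\to\Br_n(k(Y))$ is injective.
\end{lm}
\begin{proof}
Otherwise, after extending $k$, the kernel contains a non-zero symbol. By (N1) its norm variety is $(n+1)$-isotropic over $k(Y)$, hence over $k$. This is impossible.
\end{proof}

\section{Normal form of cocycles}

\subsection{The plan of the proof}

This section and the next one prove the following theorem, in which $Y$ need not be $n$-isotropic.

\begin{tm}\label{key}
Let $N$ be an $E$-motive over $k$ that is split at every prime $\p\ne\m$ and splits over $k(Y)$. If $\Br_n(k)\to\Br_n(k(Y))$ is injective, then the cocycle of $N$ is trivial in $J(Y)$.
\end{tm}

Let $F(Z)\subset E(Z)$ be the $W$-span of the images of $\Omega^c(Z)$ for $c>b$. It is closed under products, but it need not be an $O$-submodule. Since $v_n$ maps to $1$, the degrees $b<c\le pb$ suffice to span it. The theorem is the combination of two propositions.

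\begin{prop}\label{normal}
Under the assumptions of Theorem~\ref{key}, the motive $N$ has a cocycle $g$ such that the entries of $g-1$ lie in $F(Y\times Y)$.
\end{prop}

\begin{prop}\label{vanish}
Every cocycle of this form is trivial in $J(Y)$.
\end{prop}

To prove the first, we represent $N$ by a motivic spectrum and construct generators over $\X$ for a certain quotient of it. We then adjust the trivialization $s$ to these generators.

\subsection{Auxiliary spectra}

For a motivic spectrum $\bM$ we write $\bM^j=\bM^{j,0}$, and we denote its effective covers and slices by $f_w\bM$ and $s_w\bM$. We use the following facts \cite{Ho,Le,Sp}. One has $\MGL^{2*,*}=\Omega^*$ and $s_w\MGL=\Sigma^{2w,w}H\LL_w$, and the quotient of $\MGL$ by generators of $\LL$ is $H\ZZ$. Moreover,
\begin{equation}\label{conn}
(f_w\MGL)^j(Z)=0\quad\text{if }j>0\text{ or }j>\dim Z-w,
\end{equation}
and the slice filtration induces the topological filtration on $\Omega^*$.

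Let $\MGL[u^{\pm1}]=\bigoplus_i\Sigma^{2i,i}\MGL$ be the periodic graded $E_\infty$-ring \cite[Section~16]{BH}, and let $\MGL[u]$ be its non-negative part. Let $S_W$ be the ring of spherical Witt vectors \cite[Section~5.2]{Lu} and $S_O=S_W[[u_1,\dots,u_{n-1}]]$. These are $E_\infty$-rings and Moore spectra for $W$ and $O$. Put
$$R^+=\MGL[u]\wedge S_W,\qquad R=\MGL[u^{\pm1}]\wedge S_O .$$
Then $R^0(Z)=\Omega^*(Z)\otimes_\ZZ O$. Complete the $v_i$ to polynomial generators of $\LL_{(p)}$ by elements that vanish in $\BP_*$. Let $\nu_j\in R^0(k)$ be the generator of dimension $j$ minus its image in $O$, so that $R^0(k)=O[\nu_1,\nu_2,\dots]$. Define the modules
$$\bE=R/(\nu_j)_j,\qquad\bG=R/(\nu_j^3)_j,\qquad
\bF=\Sigma^{2b+2,b+1}R^+/(u^j\nu_j)_{j\ne p-1,\dots,p^{n-1}-1}.$$
They inherit \eqref{conn}. We have $\bE^0(Z)=E(Z)$, and multiplication by $u^{b+1}$ is an $R^+$-linear map $\bF\to\bE$ with image $F(Z)$ in $E(Z)$. Its cofiber $\bQ$ satisfies $\bQ^0(Z)=E(Z)/F(Z)$.

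We need $\bG$ because $\nu_j$ may act non-trivially on the spectrum $\bE$. Multiplication by $\nu$ on $R/\nu$ factors through the top cell, so its square is zero. The map $R/\nu^3\to R/\nu$ is $\nu^2$ on the top cells. Consequently
\begin{equation}\label{thick}
\nu_j^6=0\text{ on }\bG,\qquad\text{and}\qquad\bG\xrightarrow{\nu_j}\bG\to\bE\ \text{ is null}.
\end{equation}

For an $S_O$-module let $\Gamma\bM\to\bM\to C\bM$ be the local cohomology triangle for $\m$. It commutes with $f_w$. On $\bE$ it agrees with local cohomology for $(p,v_1,\dots,v_{n-1})$, which is how we define $\Gamma\bF$ and $\Gamma\bQ$. For an $R$-module put
$$\overline\bM=\mathrm{cofiber}(f_{n+1}\Gamma\bM\to\bM).$$
This is a module over $f_0R$.

\begin{lm}\label{theta}
The map $\bE\to\bQ$ factors $R^+$-linearly through $\overline\bE$.
\end{lm}
\begin{proof}
Since $O$ is the completion of $W[u_1,\dots,u_{n-1}]$, we have $\Gamma\bE=\Gamma\bF[u^{-1}]$. Thus $\Gamma\bQ$ is a shift of $\bF/(p^\infty,v_1^\infty,\dots,v_{n-1}^\infty,u^\infty)$. It is built by extensions and filtered colimits from spectra $\Sigma^{*,w}H\kappa$ with
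$$w\le b+1-\sum_{i=1}^{n-1}(p^i-1)-1=n .$$
Hence $f_{n+1}\Gamma\bQ=0$. The $R^+$-module $f_{n+1}\Gamma\bE$ is $(n+1)$-effective and $(p,v_1,\dots,v_{n-1})$-torsion, so all maps from it to $\bQ$ are null.
\end{proof}

Let $\theta$ be the composite $\overline\bG\to\overline\bE\to\bQ$, and let $\rho\in(f_1\overline\bG)^0(Z)$. By \eqref{thick}, for $y\in R^0(Z)$ the element $\theta(y\rho)\in E(Z)/F(Z)$ depends only on the image of $y$ in $E(Z)$. We claim that
\begin{align}
y\in\tau^j\ &\Longrightarrow\ \theta(y\rho)\in\tau^{j+1}+F(Z),\label{t1}\\
y\in F(Z),\ \theta(\rho)=0\ &\Longrightarrow\ \theta(y\rho)=0.\label{t2}
\end{align}
In \eqref{t1} the class $y$ lifts to $f_jR$, so $\theta(y\rho)$ comes from $(f_{j+1}\bQ)^0(Z)$. It then comes from $(f_{j+1}\bE)^0(Z)$, because $(f_{j+1}\bF)^1(Z)=0$. In \eqref{t2} the class $y$ lifts to $R^+$, and $\theta$ is $R^+$-linear.

\subsection{Generators over the \v Cech scheme}

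Let $N$ be as in Theorem~\ref{key}, a summand of $\M(Z)$, say. The kernel of $R^0(k)/(\nu_j^6)_j\to O$ is a nil ideal. So the projector of $N$, the trivialization $s$ and the splittings at $\p\ne\m$ lift to the free theory with these larger coefficients. By \eqref{thick} the projector then cuts out an $R$-module summand $\bN$ of $\underline\Hom(Z_+,\bG)$. We have $s\colon\bG^r\simeq\bN$ over $Y$, and $\bN_\p\simeq\bG_\p^r$ over $k$ for $\p\ne\m$.

Put $V=(R^0(k)/(\nu_j^3)_j)^r$, a free $O$-module. Over $Y$ the map $s$ identifies $s_0\bN$ with $HV$. As $Y$ is geometrically connected, the cohomology of $\X\times Z'$ with coefficients in $s_0\bN$ is $V$, placed in degree $0$, for every connected $Z'$. Therefore $f_0\underline\Hom(\X_+,s_0\bN)=HV$, and we obtain a map
\begin{equation}\label{slice}
s_0\bN\to HV
\end{equation}
over $k$ that is an equivalence over $Y$. At a prime $\p\ne\m$ it is a self-map of $HV_\p$, so it is an equivalence over $k$. Its cone is thus $\m$-torsion and vanishes over $\X$.

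\begin{lm}\label{gen}
The map $(f_0\overline\bN)^0(\X)\to(s_0\bN)^0(\X)=V$ is surjective.
\end{lm}
\begin{proof}
Consider the exact functor from $S_O$-modules to spectra
$$\Theta(\bM)=\mathrm{cofiber}\big(\mathrm{map}(\widetilde\X,\Gamma\bM)\to\mathrm{map}(S^0,\bM)\big),$$
and put $\Theta^j=\pi_{-j}\Theta$. It maps naturally to $\mathrm{map}(\X_+,\bM)$, by an equivalence if $\bM$ is torsion. So $\Theta$ inverts \eqref{slice} and all its Tate twists, and $\Theta^0(s_0\bN)$ surjects onto $V$. It remains to show that $\Theta^1(f_1\overline\bN)=0$. The spectrum $f_1\overline\bN$ has a finite filtration with quotients $s_1\bN,\dots,s_n\bN$ and $Cf_{n+1}\bN$.

By periodicity we may replace $s_w\bN$ with $\Sigma^{2w,w}HV$. Now $\Gamma HV=\Sigma^{-n}H\Lambda$ for the divisible $p$-primary group $\Lambda=H^n_\m(V)$. We get an exact sequence
$$0=H^{2w+1,w}(k;V)\to\Theta^1(s_w\bN)\to H^{2w+2-n,w}(\widetilde\X;\Lambda).$$
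The last group vanishes for $w<n$ by \eqref{BL1}, and for $w=n$ by the assumption on $\Br_n$.

Finally, $\Theta^1(Cf_{n+1}\bN)=(Cf_{n+1}\bN)^1(k)$. The functor $C$ is computed by the \v Cech complex of a cover of $\mathrm{Spec}\,O\setminus\{\m\}$ by $n$ principal open sets. So this group is built from localizations of $(f_{n+1}\bN)^j(k)$ with $j\ge2-n$. These vanish by \eqref{conn}, because $\bN_\p\simeq\bG^r_\p$ for $\p\neq\m$.
\end{proof}

\subsection{Proof of Proposition~\ref{normal}}

Lift the $r$ standard generators of $V$ by Lemma~\ref{gen}. Over $Y$ the lifts have the form $s\cdot(1+\rho)$, where $\rho$ is a matrix over $(f_1\overline\bG)^0(Y)$. By \eqref{t1}, $\theta(\rho)$ is represented by a matrix $y$ over $\tau^j$ for some $j\ge1$. Lift $y$ to $f_jR$ and replace $s$ with $s(1-y)^{-1}$. Then $\rho$ becomes $\rho-y-y\rho$, whose image under $\theta$ is represented over $\tau^{j+1}$ by \eqref{t1}. After finitely many steps $\theta(\rho)=0$.

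The lifts are defined over $\X$, so their two pullbacks to $Y\times Y$ agree. This means that $1+\rho_0=g(1+\rho_1)$. Applying $\theta$ we get
$$g-1\equiv-\theta\big((g-1)\rho_1\big)\mod F(Y\times Y).$$
If the entries of $g-1$ lie in $F+\tau^j$, then by \eqref{t1} and \eqref{t2} they lie in $F+\tau^{j+1}$. They lie in $\tau^1$, hence in $F$.\qed

\section{Symmetric operations and vanishing of cocycles}

In this section $\BP$ denotes the free theory with coefficients $\BP_*\otimes W$, and $\sigma$ is the Frobenius of $W$. We put $I=(v_0,v_1,\dots)$, $\mathfrak a=(v_{n+1},v_{n+2},\dots)$ and $\BP\langle n\rangle=\BP/\mathfrak a$.

\subsection{Symmetric operations}

Let $P=[p](t)/t$, so that $P\equiv\sum v_at^{p^a-1}$ modulo $I^2$. The Steenrod operation $\St\colon\BP\to\BP((t))$ is multiplicative. Its series $\gamma(z)$ is congruent to $z^p-t^{p-1}z$ modulo $I$, and its linear coefficient $\gamma_0$ is $t^{p-1}$ times an invertible power series. Vishik \cite{V1,V2} constructed a unique operation $\Phi=\sum_{r\ge0}\Phi_rt^{-r}$, with $\Phi_r\colon\BP^j\to\BP^{pj+r}$, such that
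\begin{equation}\label{Phi}
x^p-\St(x)-P\,\Phi(x)\in t\,\BP(Z)[[t]] .
\end{equation}
The construction applies to $W$-coefficients if $\St$ is extended $\sigma$-semilinearly. For $x\in\BP^j(Z)$ we have
\begin{equation}\label{St}
\St(x)=\gamma_0^j\,\sigma\Big(x+\sum c_\omega S_\omega(x)\Big),
\end{equation}
where $c_\omega\in\BP_*((t))$ and the $S_\omega$ are Landweber--Novikov operations of positive degree.

Operations and poly-operations between free theories correspond bijectively to natural transformations on products of projective spaces \cite{V3}. On such products \eqref{Phi} determines $\Phi$, which gives
\begin{align}
\Phi(x+y)&=\Phi(x)+\Phi(y)+\tfrac1p\big((x+y)^p-x^p-y^p\big),\label{sum}\\
\Phi(xy)&=\big[\Phi(x)\St(y)+\St(x)\Phi(y)+P\,\Phi(x)\Phi(y)\big]_{\le0}.\label{prod}
\end{align}
Here the bracket keeps the non-positive powers of $t$. In particular, $\sigma^{-1}\Phi_r$ is $W$-linear for $r>0$. On coefficients, the $S_\omega$ preserve $I^e$ and the $\Phi_r$ send $I^e$ to $I^{e-1}$.

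\subsection{Lifting from $F$ to $\BP$}

\begin{lm}\label{F}
The map $\bigoplus_{b<c\le pb}\BP\langle n\rangle^c(Z)\to F(Z)$ is bijective.
\end{lm}
\begin{proof}
By Sechin's theorem \cite{Se}, $\Omega^*(Z)_{(p)}$ is built by extensions and filtered unions from free modules and modules $\LL/I(p,m)\cdot x$ with $\deg x\ge(p^m-1)/(p-1)$. Here $I(p,m)=(v_0,\dots,v_{m-1})$. The source of our map is a right exact functor of the $\LL$-module, and $-\otimes_\LL O$ is exact on such modules. So it suffices to check injectivity on the cyclic ones. For free modules and for $m\le n$ it follows from the inclusion of a polynomial ring in a power series ring. For $m>n$ the source is zero, because $\deg x>pb$.
\end{proof}

The next lemma is an algebraic form of Wilson's splitting \cite{Wi,BJW}. We need an explicit formula for the projector.

\begin{lm}\label{proj}
Let $b<c\le pb$ and $r_m=p^m-1-(p-1)c$. Consider the $W$-linear operation $\Psi=\sum_{m>n}v_m\sigma^{-1}\Phi_{r_m}$ on $\BP^c$. For each $d$ there is a polynomial $\pi$ in $\Psi$, with constant term $1$, that kills $(\mathfrak a\BP(Z))^c$ whenever $\dim Z\le d$.
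\end{lm}
\begin{proof}
Note that $r_m>0$ for $m>n$. We may work with $\ZZ_{(p)}$-coefficients. Filter $(\mathfrak a\BP(Z))^c$ by the subgroups spanned by the products $az$ with $a\in\mathfrak a$ and $\deg z\ge j$. Let $\deg z=j$, so that $a$ has dimension $|a|=j-c$. By \eqref{St} and \eqref{prod}, $\Psi(az)\equiv\Psi_j(a)z$ modulo the next step, where
$$\Psi_j(a)=\sum_{m>n}v_m\cdot\big(\text{coefficient of }t^{-r_m}\text{ in }\Phi(a)\gamma_0^j\big).$$
By the Cayley--Hamilton theorem it suffices to show that $\Psi_j$ is an automorphism of the part of $\mathfrak a$ of dimension $j-c$. By Nakayama's lemma we can check this on the associated graded for the $I$-adic filtration.

There $P=\sum v_it^{p^i-1}$. Let $P_m$ be the sum of the terms with $i\le m$, and let $P'_m=P_m-P$. Comparing coefficients in $\St([p])(\gamma(z))=\gamma([p](z))$ modulo $I^2$ gives $\St(v_m)=t^{-p(p^m-1)}P_m$, cf.\ \cite{V2}. Take $a=v_{a_1}\cdots v_{a_e}$ with $0\le a_1\le\dots\le a_e$ and $a_e>n$. We have the telescoping identity
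$$\prod_iP_{a_i}=P\cdot U+\prod_iP'_{a_i},\qquad U=\sum_{l=1}^e\ \prod_{i<l}P_{a_i}\prod_{i>l}P'_{a_i}.$$
The product $\prod P'_{a_i}$ has order greater than $p|a|$ in $t$. So \eqref{Phi} gives $\Phi(a)=-[t^{-p|a|}U]_{\le0}$, and
$$\Psi_j(a)=\pm\sum_{m>n}v_m\cdot\big(\text{coefficient of }t^{|a|-(p^m-1)}\text{ in }U\big).$$
The monomials that occur have the form $v_m\prod_{i\ne l}v_{a_i'}$ and dimension $|a|$, where $a'_i\le a_i$ for $i<l$ and $a_i'>a_i$ for $i>l$. Order monomials lexicographically by their increasing sequences of indices. If $a_i'<a_i$ for some $i<l$, the monomial is smaller than $a$. Otherwise, for $l<e$ the dimension forces $m<a_l$, and the monomial is again smaller. For $l=e$ we get $a$ itself, exactly once. Thus $\Psi_j$ is triangular with diagonal entries $\pm1$.
\end{proof}

Since $\pi\equiv\mathrm{id}$ modulo $\mathfrak a$, it defines a natural additive section of $\BP^c\to\BP\langle n\rangle^c$ on varieties of dimension at most $d$.

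\subsection{Words and weights}

Let $g$ be as in Proposition~\ref{vanish}, and take $d=(p+1)\dim Y$. Decompose $g-1$ by Lemma~\ref{F} and apply the section. We obtain matrices $x_c$ over $\BP^c(Y\times Y)$ for $b<c\le pb$.

A \emph{word} is an entry of some $x_c$ together with a finite sequence of operations $\sigma^{\pm1}$, $S_\omega$, $\Phi_r$ applied to it. Its \emph{weight} is $c/(p^n-1)$ plus the number of operations $\Phi_r$ used. Every word has positive degree, and its weight exceeds $1/(p-1)$. This inequality is the reason for the bound $c>b$.

A \emph{monomial of length $l\ge1$} on a power of $Y$ is a product $a\varphi_1\cdots\varphi_l$, where $a\in I^e$ is homogeneous and each $\varphi_i$ is a word pulled back from two consecutive factors. Its weight is the sum of the weights of the $\varphi_i$ minus $e$.

The operations $\sigma^{\pm1}$ and $S_\omega$ send a monomial to a sum of monomials of the same length and no greater weight. By \eqref{St} and \eqref{prod}, so does $\Phi_r$, except that the weight may grow by $1$. Hence $\pi$ preserves lengths and does not raise weights.

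Write the identity $g_{0p}=g_{01}\cdots g_{p-1,p}$ in components by Lemma~\ref{F}. A product of total degree $c+e(p^n-1)$ enters the component of degree $c$ with the factor $v_n^e$. Applying $\pi$ we get
\begin{equation}\label{copr}
(x_c)_{0p}=\sum_{i=1}^p(x_c)_{i-1,i}+\Big(\text{monomials of length}\ge2\text{ and weight}\le\frac c{p^n-1}\Big).
\end{equation}
Let $\B\subset\BP(Y\times Y)$ be the graded subalgebra generated by the coefficients and the words. The analogue of \eqref{copr} on $Y^3$ shows, by induction on $j$, that each $z\in\B$ has an expansion
\begin{equation}\label{expand}
z_{0j}=\sum z^1_{01}z^2_{12}\cdots z^j_{j-1,j},\qquad z^i\in\B .
\end{equation}

\begin{lm}\label{weights}
Let $\varphi$ be a word of weight $\lambda$. Then $(\Phi_0\varphi)_{0p}$ is the sum of $(p-1)!\,\varphi_{01}\cdots\varphi_{p-1,p}$, of monomials of length different from $p$, and of monomials of length $p$ and weight less than $p\lambda$.
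\end{lm}
\begin{proof}
Put $\eta=\max(0,\lambda-p/(p-1))$. Let $\psi$ be an initial segment of $\varphi$, of weight $w$. We claim that $\psi_{0p}-\sum_i\psi_{i-1,i}$ is a sum of monomials of lengths $l\ge2$ and weights at most $w+(l-1)\eta$.

For the entries of $x_c$ this is \eqref{copr}. The claim is preserved by the additive operations. When $\Phi_0$ is applied, \eqref{sum} also contributes products of $p$ monomials. Such a product of total length $l$ has weight at most $pw+(l-p)\eta$. This does not exceed $w+1+(l-1)\eta$, because $w\le\lambda-1\le\eta+1/(p-1)$. The claim follows.

Now apply $\Phi_0$ to $\varphi_{0p}$. The extra terms of length $p$ in \eqref{sum} are products of the $\varphi_{i-1,i}$. Apart from $(p-1)!\prod_i\varphi_{i-1,i}$ they have a repeated factor; we set these aside, see the convention below. All other terms of length $p$ have weight at most $\lambda+(p-1)\eta+1$. This is less than $p\lambda$, because $\lambda>1/(p-1)$.
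\end{proof}

In Lemma~\ref{weights} and in its application we work modulo the monomials that omit one of the $p$ pairs of consecutive factors. The terms set aside in the proof are of this kind, and the functionals used below vanish on them.

\subsection{Proof of Proposition~\ref{vanish}}

Suppose that $g$ is non-trivial in $J(Y)$. The image of $\B$ in $J(Y)$ is then a local algebra different from $\kappa$. So some linear functional $D_1$ on $J(Y)$ induces a non-zero $\varepsilon$-derivation $\B\to\kappa$, linear over the coefficients. We can write $D_1(z)=\varepsilon\,\mathrm{pr}_{0*}(z\xi)$ with $\xi\in h(Y\times Y)$. For $z\in\B$ define
$$D_j(z)=\varepsilon\,\mathrm{pr}_{0*}(z_{0j}\,\xi_{01}\cdots\xi_{j-1,j}).$$
The functional $D_1$ kills the multiples of $A^+$. Integrating over the factors from the last to the first, we therefore get $D_j(z)=\sum D_1(z^1)\cdots D_1(z^j)$ for any expansion \eqref{expand}. It follows that $D=D_j$ and $D'=D_{pj}$ satisfy
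\begin{equation}\label{conv}
D'(z)=\sum D(z^1)\cdots D(z^p)
\end{equation}
for any expansion of $z_{0p}$. Thus $D'$ is the $p$-th convolution power of $D$. By the Leibniz formula, it is a derivation if $D$ is.

Assume that $D$ is a non-zero derivation, and let $i$ be the largest degree in which it does not vanish. In degree $i$ it kills $I\B$, and it kills constants and products of words. Hence $D(\varphi)\ne0$ for some word $\varphi$ of degree $i>0$. Choose such a $\varphi$ of least weight $\lambda$.

We compute $D'(\Phi_0\varphi)$ by \eqref{conv}. A monomial contributes only if it has exactly one word on each pair of consecutive factors and $D$ is non-zero on all these words. The total degree is $pi$ and coefficients have non-positive degree. So all the words have degree $i$, and the coefficient is a unit of $W$. The monomial then has length $p$ and weight at least $p\lambda$. By Lemma~\ref{weights},
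$$D'(\Phi_0\varphi)=(p-1)!\,D(\varphi)^p\ne0 .$$
Thus $D'$ is a derivation that does not vanish in degree $pi$. By iteration the $D_{p^e}$ are non-zero in arbitrarily large degrees. But $\B$ vanishes in degrees above $2\dim Y$, a contradiction. This proves Proposition~\ref{vanish} and Theorem~\ref{key}.\qed

\section{Classification of Morava motives}

\subsection{The exponential}

Here $\BP\langle n-1\rangle$ has coefficients $\ZZ_{(p)}[v_1,\dots,v_{n-1}]$.

\begin{lm}\label{exp}
There are a natural homomorphism $\exp\colon\BP\langle n-1\rangle^b(Z)\to E(Z)^\times$ and a unit $a\in O$ such that $\exp(x)\equiv1+a\tilde x$ modulo $\tau^{b+1}$ for every lift $\tilde x\in\BP^b(Z)$ of $x$.
\end{lm}
\begin{proof}
Let $B_j$ be the $j$-th space of the topological $\Omega$-spectrum $\BP\langle n-1\rangle$, and let $B=B_{2b}$. By \cite{Wi} the homology of $B$ is even and torsion-free. So $\mathcal H=MU_*(B)\otimes_\LL O$ is a commutative Hopf algebra, free over $O$.

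We claim that $\mathcal H/\m$ is reduced. The algebra $\K(n)_*K(\ZZ_{(p)},n+1)$ is a union of \'etale algebras \cite{RW}, which settles the case $n=1$. For $n>1$ there is an exact sequence of Hopf algebras
$$\K(n)_*\to\K(n)_*K(\ZZ_{(p)},n+1)\to\K(n)_*B\xrightarrow{v_{n-1}}\K(n)_*B_{2b-2(p^{n-1}-1)}$$
by \cite[Proposition~1.16]{RWY}, see also \cite{KW}. The last algebra is polynomial by \cite{Wi}. An extension of reduced affine group schemes over $\kappa$ is reduced, and the claim follows.

Thus $\mathcal H/\m$ is a countable union of smooth Hopf algebras, and it has a $\kappa$-point at which the class of the bottom cell $S^{2b}\to B$ is non-zero. Its cotangent complex is a free module in degree $0$, so this point lifts to a ring homomorphism $\mathcal H\to O$. This is a class in the E-cohomology of $B$ that turns sums into products and restricts to $1+a\cdot(\text{generator})$ on $S^{2b}$, with $a$ a unit.

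The topological and algebraic theories agree on products of projective spaces, so \cite{V3} yields the homomorphism $\exp$. On the $2b$-th space of $\BP$ the class $\exp(x)-1-a\tilde x$ vanishes on the bottom cell. That space has even torsion-free homology. The class is therefore a convergent $O$-linear combination of operations $\BP^b\to\BP^j$ with $j>b$, which gives the congruence.
\end{proof}

\subsection{The motives $L_\alpha$}

Let $\alpha\in\Br_n(k)$, and choose an $n$-isotropic $Y$ that kills it. By \eqref{BL2}, $\alpha$ lies in $H^{n+2,n}(\X;\ZZ_{(p)})$. Apply successively the connecting maps for $\BP\langle i\rangle/v_i=\BP\langle i-1\rangle$, where $1\le i<n$. As in topology \cite{Ta}, this produces a class in $\BP\langle n-1\rangle^{2b+1,b}(\X)$. That group vanishes on $Y$, so the class defines an additive cocycle $x\in\BP\langle n-1\rangle^b(Y\times Y)$ up to coboundaries.

Let $L_\alpha$ be the motive with cocycle $\exp(x)$, given by Lemma~\ref{desc}. Comparing $Y$ and $Y'$ with $Y\times Y'$ shows that it does not depend on $Y$. The construction is natural in $k$, and $L_{\alpha+\alpha'}\cong L_\alpha\otimes L_{\alpha'}$.

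Now let $\beta$ be a non-zero symbol and take $Y=X$, its norm variety. Modulo $p$ the connecting maps reduce to the Milnor operations, up to units \cite[Section~6]{Ho}. So $x$ reduces to a non-zero multiple of a cocycle $\rho$ as in (N3). Since $\dim X=(p-1)b$, Lemma~\ref{exp} shows that the cocycle $g$ of $L_\beta$ satisfies, on $X_{k(X)}$,
\begin{equation}\label{pt}
(g-1)^{p-1}\in\tau^{\dim X},\qquad\deg(g-1)^{p-1}\in O^\times .
\end{equation}
If $g$ were a coboundary, the restriction of $g-1$ to $X_{k(X)}$ would come from $\tau^1E(X)$, and \eqref{pt} would contradict \eqref{deg}. Hence $L_\beta$ is non-trivial. Every non-zero class becomes a non-zero symbol over some field, so $\alpha\mapsto L_\alpha$ is injective.

The rings $\mathrm{End}(L_\alpha)=O$ are local, so the Krull--Schmidt theorem holds for sums of the $L_\alpha$.

\subsection{Proof of Theorem~\ref{A}}

A sum of motives $L_\alpha$ is split by a product of $n$-isotropic varieties. Conversely, let $N$ split over $k(Y)$, with $Y$ $n$-isotropic. We argue by induction on $n$, for all $k$ and $\kappa$ at once.

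\emph{Step 1: $N$ is split at each $\p\ne\m$.} If $p\notin\p$, average $s$ against a zero-cycle of degree $1$ with rational coefficients. The result is invertible over $k(Y)$, because $g\equiv1$ modulo $\tau^1$, and Lemma~\ref{desc} applies.

Otherwise the formal group has some height $1\le m<n$ at $\p$. Complete $p,u_1,\dots,u_{m-1}$ to a regular system of parameters of $O_\p$, and divide by the added parameters. Pass to a complete flat local extension $O'$ with maximal ideal $(p,u_1,\dots,u_{m-1})$ and algebraically closed residue field. By Lubin--Tate theory, $E\otimes_OO'$ is a Morava E-theory of height $m$, up to a change of orientation. By induction $N\otimes O'$ is a sum of motives $L_\alpha$ with $\alpha\in\Br_m(k)$. These classes die over $k(Y)$, so they are zero by Lemma~\ref{inj}. Hence $\Hom(\un,N)\to\Hom(\un,N_{k(Y)})$ is surjective at $\p$, and Lemma~\ref{desc} applies again.

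\emph{Step 2: reduction to one norm variety.} By Theorem~\ref{key} and Lemma~\ref{split}, $N$ splits at the top of a norm tower. Consider the first stage at which $N$ is a sum of motives $L_\alpha$. It is not a limit stage. So it suffices to prove the following: if $X$ is the norm variety of $\beta\ne0$ and $N_{k(X)}\cong\bigoplus_{i=1}^rL_{\alpha_i}$, then $N$ is a sum of motives $L_\alpha$. If $r=0$, then $N=0$ by Lemma~\ref{desc}. By induction on $r$, it is enough to split off one summand $L_\alpha$.

\emph{Step 3: $\alpha_1$ comes from $k$.} Over $k(X\times X)$ the Krull--Schmidt theorem gives $\mathrm{pr}_0^*\alpha_1=\mathrm{pr}_1^*\alpha_i$ for some $i$. So the residue of $\alpha_1$ at a divisor $D\subset X$ dies over $k(D)(X)$. It is therefore zero, as $X$ has a $k(D)$-point. Thus $\alpha_1$ is unramified, and so is $\alpha_i$. Restricting to the diagonal we find $\alpha_1=\alpha_i$. Hence $\alpha_1\in H^0(\X,\mathcal Br_n)$, and it comes from $k$ by \eqref{BL2} and (N2). After twisting $N$ we may assume that $\alpha_1=0$.

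\emph{Step 4: the summand.} By Lemma~\ref{nil} there are morphisms $f\colon\un\to N$ and $f'\colon N\to\un$ over $X$ with $f'f=1$. The class $y=f'_0f_1\in E(X\times X)$ has rank $1$. Let $s$ be the trivialization of $L_\beta$ with cocycle $g$. By \eqref{pt} the degree of $y(g-1)^{p-1}$ on $X_{k(X)}$ is a unit. So the degree of $yg^a$ is a unit for some $0\le a<p$.

Push $f\otimes s^a$ forward along $X$ to obtain $\bar f\colon\un\to N\otimes L_\beta^a$ over $k$. The rank of $(f'\otimes s^{-a})\bar f\in E(X)$ is $\deg(yg^a)$, so this element is invertible. Thus $\bar f$ has a left inverse over $X$, and by averaging it has one over $k$. Hence $L_{-a\beta}$ is a summand of $N$.\qed

\section{Application: motives of projective homogeneous varieties}

\subsection{Preliminary lemmata}

By a \emph{flag variety} we mean a projective homogeneous variety under a semisimple group $G$ of inner type. Its motive satisfies the Rost nilpotence principle for free theories \cite{GV}. The endomorphism ring of its $E$-motive is thus an extension of a finite $O$-algebra by a nil ideal, and the Krull--Schmidt theorem holds. The same applies to Chow motives with $\ZZ_p$-coefficients. By \cite{CGM,Br} the motive is a sum of Tate twists of motives of flag varieties of the anisotropic kernel of $G$. Each of these varieties is a point or has no rational point.

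\begin{lm}\label{local}
If $M_{\K(m)}$ is split for $1\le m<n$, then $M_E$ is split at every $\p\ne\m$.
\end{lm}
\begin{proof}
By Rost nilpotence, $M$ is split for a given free theory if and only if all classes on $M$ and on its dual over $\bar k$ are rational. For a local coefficient ring this can be tested over the algebraic closure of the residue field. In characteristic $0$ it holds because $G$ is of inner type.

The total Landweber--Novikov operation, corrected by Todd classes, sends a cobordism lift of $M$ to another lift of $M$, and lifts are unique up to isomorphism \cite{VY}. So the condition depends only on the isomorphism class of the formal group. Over an algebraically closed field that class is determined by the height.
\end{proof}

\begin{lm}\label{rat}
Let $K=k(Y)$. Suppose that $\M(Y)_K$ is the sum of $\un^\ell$ and of motives of varieties that are not $n$-isotropic. Let $N$ be a summand of $\M(Y)$ that splits over $K$, with cocycle trivial in $J(Y)$. Then the image of $\Hom(\un,N_K)$ in $T$ lies in $A$.
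\end{lm}
\begin{proof}
The assumption gives $\dim T=\ell$ and identifies the numerical quotient of $h(Y_K\times Y_K)$ with $T\otimes T$. Let $A_2\subset T\otimes T$ be the image of $h(Y\times Y)$. We view $h(Y\times Y)$ as the morphisms $\un\to\M(Y)$ over the first factor.

Lift the summand $\un^\ell$ to $Y$ by Lemma~\ref{nil}. It gives $\ell$ elements of $A_2$ that span a free direct summand of rank $\ell$ of the $(T\otimes1)$-module $T\otimes T$. So the complementary projector acts by zero. These elements are therefore a basis of $A_2$ over $A\otimes1$ and of $T\otimes T$ over $T\otimes1$. In particular, $\varepsilon\otimes1$ identifies $\kappa\otimes_AA_2$ with $T$. By symmetry $A_2\otimes_AT=T\otimes T$. We obtain an isomorphism
$$T\otimes_AT=\kappa\otimes_AA_2\otimes_AT=J(Y)\otimes T .$$
It sends $e\otimes e'$ to $\tilde e\,(1\otimes e')$, where $\tilde e\in A_2$ is any lift of $e$.

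A minimal surjection $A^q\to T$ has $q=\dim J(Y)$, so it becomes an isomorphism after $-\otimes_AT$. As $A\subset T$, it is injective. Thus $T$ is free over $A$.

Let $e_1,\dots,e_r$ be the basis of $\Hom(\un,N_K)$ given by $s$. The $j$-th component of $s$ is a lift $\tilde e_j\in A_2$, and $\tilde e_j=\sum_ig_{ij}\otimes e_i$, where the $g_{ij}$ are the matrix entries of the cocycle. Its image in $J(Y)\otimes T$ is $1\otimes e_j$. So $e_j\otimes1=1\otimes e_j$ in $T\otimes_AT$, and $e_j\in A$ by faithfully flat descent.
\end{proof}

\subsection{Motives over an $n$-closed field}

\begin{prop}\label{closed}
Let $k$ be $n$-closed, and let $N$ be a summand of the $E$-motive of a flag variety of $G$. If $N$ is split at every $\p\ne\m$, then $N$ is split.
\end{prop}
\begin{proof}
We use induction on the rank of the anisotropic kernel. Suppose that $N$ is not split. By the Krull--Schmidt theorem we may assume that $G$ is anisotropic and that $N\ne0$ is a summand of $\M(Y_0)$ for a flag variety $Y_0$ of positive dimension. Let $K'$ be an $n$-closure of $k(Y_0)$. By induction $N_{K'}$ is split.

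Let $Y$ be the flag variety of $G$ whose type is that of a minimal parabolic subgroup of $G_{K'}$. The generic fiber of $Y\to Y_0$ has a $K'$-point, so it is $n$-isotropic. Hence $N$ is a summand of $\M(Y)$.

Put $K=k(Y)$. The extension $K'(Y)/K'$ is purely transcendental, so $G$ has the same Tits index over $K$, $K'$ and $K'(Y)$. As $K'$ is $n$-closed, the positive-dimensional flag varieties of the anisotropic kernel are not $n$-isotropic over $K'(Y)$, nor over $K$. So $\M(Y)_K$ has the form required in Lemma~\ref{rat}. Moreover, a non-zero summand of the motive of such a variety cannot split over $K'(Y)$, since a summand $\un$ gives a class of degree $1$. As $N$ splits over $K'(Y)$, the Krull--Schmidt theorem shows that $N_K$ is split.

Since $\Br_n(k)=0$, Theorem~\ref{key} and Lemma~\ref{rat} apply to $N$. They also apply to its dual, which is again a summand of $\M(Y)$. The pairing between $\Hom(\un,N_K)$ and $\Hom(\un,N^\vee_K)$ is perfect, so there are $e,e'\in A$ with $\deg(ee')=1$. Thus $Y$ is $n$-isotropic and has a $k$-point. This contradicts the anisotropy of $G$.
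\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{B}]
By Lemma~\ref{local} and Proposition~\ref{closed}, $M_E$ splits over an $n$-closure of $k$. So it splits over the function field of an $n$-isotropic variety, and Theorem~\ref{A} applies. The multiset is unique by the Krull--Schmidt theorem.

Now let $L$ be any invertible summand of $M_E$. Over an $n$-closure it is a summand of $\M(Y)$, where $Y$ is a point or is not $n$-isotropic. The trace of $\mathrm{id}_L$ is a unit and is the degree of a class on $Y$. So $Y$ is a point, and Theorem~\ref{A} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Assume (ii), and suppose that the Morava motives of $M$ are split at all heights below $m\le n$. By Theorem~\ref{B} the $E$-motive of height $m$ is $\bigoplus L_{\alpha_i}$. It splits over $K$, so the $\alpha_i$ die over $K$ and are zero. Hence $M_{\K(m)}$ is split, and (i) follows by induction.

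Assume (i), and let $K$ be an $(n+1)$-closure of $k$. The maps in (ii) are injective by Lemma~\ref{inj}. By Lemma~\ref{local} and Proposition~\ref{closed}, the $E$-motive of $M_K$ of height $n+1$ is split. An indecomposable non-Tate summand of $M_K$ would lie on a flag variety without $K$-points. Its split $E$-motive would make that variety $(n+1)$-isotropic, which is impossible over $K$. Therefore $M_K$ is split.
\end{proof}

\begin{thebibliography}{GLPS}
\bibitem[BH]{BH} T.~Bachmann, M.~Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).
\bibitem[BJW]{BJW} J.~M.~Boardman, D.~C.~Johnson, W.~S.~Wilson, \emph{Unstable operations in generalized cohomology}, Handbook of Algebraic Topology, 1995.
\bibitem[Br]{Br} P.~Brosnan, \emph{On motivic decompositions arising from the method of Bia\l ynicki-Birula}, Invent. Math. 161 (2005).
\bibitem[Bw]{Bw} W.~Browder, \emph{Torsion in H-spaces}, Ann. of Math. 74 (1961).
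\bibitem[CGM]{CGM} V.~Chernousov, S.~Gille, A.~Merkurjev, \emph{Motivic decomposition of isotropic projective homogeneous varieties}, Duke Math. J. 126 (2005).
\bibitem[GLPS]{GLPS} N.~Geldhauser, A.~Lavrenov, V.~Petrov, P.~Sechin, \emph{Morava K-theory of orthogonal groups and motives of projective quadrics}, arXiv:2011.14720.
\bibitem[GV]{GV} S.~Gille, A.~Vishik, \emph{Rost nilpotence and free theories}, Doc. Math. 23 (2018).
\bibitem[Ho]{Ho} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. 702 (2015).
\bibitem[KW]{KW} T.~Kashiwabara, W.~S.~Wilson, \emph{The Morava K-theory and Brown--Peterson cohomology of spaces related to BP}, J. Math. Kyoto Univ. 41 (2001).
\bibitem[LP]{LP} A.~Lavrenov, V.~Petrov, \emph{Morava K-theory and Rost invariant}, arXiv:2306.13605.
\bibitem[LS]{LS} A.~Lavrenov, P.~Sechin, \emph{Invertible Morava motives in quadrics}, arXiv:2504.20029.
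\bibitem[Le]{Le} M.~Levine, \emph{Comparison of cobordism theories}, J. Algebra 322 (2009).
\bibitem[LM]{LM} M.~Levine, F.~Morel, \emph{Algebraic cobordism}, Springer, 2007.
\bibitem[Lu]{Lu} J.~Lurie, \emph{Elliptic cohomology II: Orientations}, preprint, 2018.
\bibitem[MS]{MS} A.~Merkurjev, A.~Suslin, \emph{Motivic cohomology of the simplicial motive of a Rost variety}, J. Pure Appl. Algebra 214 (2010).
\bibitem[Pa]{Pa} I.~Panin, \emph{On the algebraic K-theory of twisted flag varieties}, K-Theory 8 (1994).
\bibitem[PS]{PS} V.~Petrov, N.~Semenov, \emph{Hopf-theoretic approach to motives of twisted flag varieties}, Compos. Math. 157 (2021).
\bibitem[RW]{RW} D.~Ravenel, W.~S.~Wilson, \emph{The Morava K-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. 102 (1980).
\bibitem[RWY]{RWY} D.~Ravenel, W.~S.~Wilson, N.~Yagita, \emph{Brown--Peterson cohomology from Morava K-theory}, K-Theory 15 (1998).
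\bibitem[Ro]{Ro} M.~Rost, \emph{On the basic correspondence of a splitting variety}, notes, 2006.
\bibitem[Se]{Se} P.~Sechin, \emph{On the structure of algebraic cobordism}, Adv. Math. 333 (2018).
\bibitem[SS]{SS} P.~Sechin, N.~Semenov, \emph{Applications of the Morava K-theory to algebraic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).
\bibitem[Sp]{Sp} M.~Spitzweck, \emph{Relations between slices and quotients of the algebraic cobordism spectrum}, Homology Homotopy Appl. 12 (2010).
\bibitem[SJ]{SJ} A.~Suslin, S.~Joukhovitski, \emph{Norm varieties}, J. Pure Appl. Algebra 206 (2006).
\bibitem[Ta]{Ta} H.~Tamanoi, \emph{The image of the BP Thom map for Eilenberg--MacLane spaces}, Trans. Amer. Math. Soc. 349 (1997).
\bibitem[V1]{V1} A.~Vishik, \emph{Symmetric operations for all primes and Steenrod operations in algebraic cobordism}, Compos. Math. 152 (2016).
\bibitem[V2]{V2} A.~Vishik, \emph{Algebraic cobordism as a module over the Lazard ring}, Math. Ann. 363 (2015).
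\bibitem[V3]{V3} A.~Vishik, \emph{Operations and poly-operations in algebraic cobordism}, Adv. Math. 366 (2020).
\bibitem[V4]{V4} A.~Vishik, \emph{Isotropic and numerical equivalence for Chow groups and Morava K-theories}, Invent. Math. 237 (2024).
\bibitem[VY]{VY} A.~Vishik, N.~Yagita, \emph{Algebraic cobordisms of a Pfister quadric}, J. London Math. Soc. 76 (2007).
\bibitem[VZ]{VZ} A.~Vishik, K.~Zainoulline, \emph{Motivic splitting lemma}, Doc. Math. 13 (2008).
\bibitem[Vo1]{Vo1} V.~Voevodsky, \emph{Bloch--Kato conjecture for $\ZZ/2$-coefficients and algebraic Morava K-theories}, preprint, 1995.
\bibitem[Vo2]{Vo2} V.~Voevodsky, \emph{On motivic cohomology with $\ZZ/l$-coefficients}, Ann. of Math. 174 (2011).
\end{thebibliography}
\end{document}
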